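\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{ass}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ic}{\mathrm{i}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bL}{\mathbf{\Lambda}}
\newcommand{\bS}{\mathbf{\Sigma}}
\newcommand{\bG}{\mathbf{\Gamma}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\YY}{\mathcal{Y}}
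\newcommand{\FF}{\mathcal{F}}
\newcommand{\SA}{\mathcal{S}}
\newcommand{\NN}{\mathcal{N}}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\title{Rate of convergence for polynomials of\\ Hilbert space valued processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a Hilbert space valued Bernoulli-shift process with $p\in(2,3]$ moments and rapidly decaying dependence. We prove that every continuous polynomial of the normalized sum, or of the whole partial sum path, satisfies the Berry--Esseen bound of optimal order $n^{1-p/2}$. The polynomial may have any degree and may be arbitrarily degenerate. The bound extends to polynomial maps, uniformly over semialgebraic sets of bounded complexity. Our only condition on the covariance is a necessary one, and it is void for IID summands. The proof rests on a structure theorem: every polynomial factors through finitely many polynomials that are jointly non-degenerate in the sense of Malliavin.
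\end{abstract}

\section{Introduction}

Let $\{X_k\}_{k\in\Z}$ be a centered stationary process in a separable real Hilbert space $\HH$, and put $S_n=X_1+\dots+X_n$. Under mild conditions $n^{-1/2}S_n$ converges weakly to a centered Gaussian vector $Z_{\bL}$, whose covariance operator $\bL$ is the long-run covariance of the process. In applications this theorem is used through a functional $Q:\HH\to\R$, and its accuracy is measured by
\begin{equation}\label{eq_delta}
\Delta_n(Q)=\sup_{x\in\R}\bigl|P\bigl(Q(n^{-1/2}S_n)\le x\bigr)-P\bigl(Q(Z_{\bL})\le x\bigr)\bigr|.
\end{equation}
A basic question is for which $Q$ this error has the classical order $n^{-1/2}$. Smoothness of $Q$ is not enough. Rhee and Talagrand \cite{RT} constructed equivalent, infinitely differentiable norms on $\HH$ for which $\Delta_n$ decays arbitrarily slowly, even for bounded IID summands.

The case studied most is that of balls, $Q(x)=\|x+\mu\|^2$. For independent summands we refer to \cite{G79,Yu,Ul,BG} and the survey \cite{BGPR}. Under dependence, Tikhomirov \cite{Ti} obtained the order $n^{-1/2}\log^2 n$ for geometrically $\varphi$-mixing sequences. Our starting point is the work of Jirak \cite{J18}. Assuming thirteen positive eigenvalues, it gives the optimal order for linear and for one-dependent processes, and $(\log n/n)^{1/2}$ for geometrically dependent Bernoulli shifts with $9/2$ moments. For real valued Bernoulli shifts, optimal bounds are available in \cite{J16,J26}, and for Studentized sums and U-statistics in \cite{JW}. In $\R^d$, Ling \cite{Ling} recently obtained a dimension-free constant for convex sets. That bound involves the third moments of the standardized summands, which are infinite when the covariance has infinite rank.

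Polynomials are the natural next class. They include von Mises statistics of every order and even Schatten norms. Two kinds of results are known for them, both for independent summands. The first kind reaches the order $n^{-1/2}$, and even asymptotic expansions, under a non-degeneracy hypothesis; see G\"otze \cite{G84,G86} and \cite{BGPR}. Roughly, the gradient of $Q$ at $Z_{\bL}$ must be small only with very small probability. This fails already for the square of a centered quadratic form, and more generally whenever the limit has an unbounded density. The second kind needs no such hypothesis. It combines Lindeberg's method with the Carbery--Wright inequality \cite{CW}; see \cite{MOO,HAO} and the earlier work \cite{Rotar}. For degree $d$ the resulting exponent of $n$ is only of order $1/d$, and this is essentially sharp if the polynomial and the distribution may change with $n$ \cite{HAO}. To our knowledge, the true rate for a given polynomial has remained unknown, even for cubic polynomials of bounded IID sums.

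We show that no non-degeneracy is needed. With three moments, $\Delta_n(Q)=O(n^{-1/2})$ for \emph{every} continuous polynomial $Q$. This holds for weakly dependent Bernoulli shifts, for joint distributions, and for polynomials of the partial sum path. The reason is algebraic. All the degeneracy of $Q$ can be moved into a polynomial $\Phi$ of finitely many real variables: we have $Q=\Phi(y_1,\dots,y_r)$, where the polynomials $y_1,\dots,y_r$ are jointly non-degenerate. A level set of $Q$ then becomes a semialgebraic subset of $\R^r$, and the singularities of $\Phi$ do no harm.

Section \ref{sec_gauss} contains the structure theorem, and Section \ref{sec_main} the Berry--Esseen bounds. All proofs are in Section \ref{sec_proofs}. We write $\|\cdot\|$ for Hilbert and operator norms, $|\cdot|$ for the Euclidean norm, and $\|X\|_q=\E[\|X\|^q]^{1/q}$. The $l$-th Fr\'echet derivative of $f$ is the multilinear form $\nabla^lf(x)[v_1,\dots,v_l]$. The symbol $\lesssim$ hides a constant that does not depend on $n$.

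\section{Main results: Gaussian polynomials}\label{sec_gauss}

For $j\ge0$ let $\PP_j$ be the space of functions $x\mapsto T[x,\dots,x]$, where $T$ is a bounded $j$-linear form on $\HH$. The elements of the algebra $\PP=\bigoplus_j\PP_j$ are called \emph{polynomials}, and a \emph{polynomial map} is a map into a Euclidean space with components in $\PP$. For $j\ge1$ let
\[
\DD_j=\operatorname{span}\{fg:\ f\in\PP_i,\ g\in\PP_{j-i},\ 0<i<j\}.
\]
Only finite sums are allowed here. Thus $\DD_1=\{0\}$, and $\DD_2$ consists of the quadratic forms of finite rank. We call a family $Y=(y_1,\dots,y_r)$ of homogeneous polynomials of positive degrees \emph{regular} if, for every $j$, its members of degree $j$ are linearly independent modulo $\DD_j$.

Given an orthonormal basis $\{e_l\}$ of $\HH$, let $\partial_l$ be the derivative in direction $e_l$, and put
\begin{equation}\label{eq_J}
J_N(x)=\det\Bigl(\sum_{l\le N}\partial_ly_i(x)\,\partial_ly_{i'}(x)\Bigr)_{1\le i,i'\le r}.
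\end{equation}

\begin{thm}\label{thm_structure}
Let $Z$ be a centered Gaussian vector in $\HH$ with injective covariance operator.
\begin{description}
\item[(i)] Every non-constant polynomial map on $\HH$ can be written as $\Phi\circ Y$, where $Y=(y_1,\dots,y_r)$ is regular and $\Phi$ is a polynomial map on $\R^r$.
\item[(ii)] Let $Y$ be regular. For every orthonormal basis and every $b>0$ there are $N$ and $C$ such that
\[
P\bigl(J_N(Z+x)\le t\bigr)\le C(1+\|x\|)^C\,t^b\qquad\text{for all }x\in\HH,\ t>0.
\]
\item[(iii)] If $Y$ is regular, then $Y(Z+x)$ has a density in the Schwartz space of $\R^r$. Each of its Schwartz seminorms grows at most polynomially in $\|x\|$.
\end{description}
\end{thm}

Part (i) is elementary. The point of the theorem is that the purely algebraic notion of regularity implies the analytic estimate (ii).

\begin{rem}
Splitting polynomials until no further splitting is possible is the regularization method of Schmidt \cite{Sch}, Green and Tao \cite{GT}, and Ananyan and Hochster \cite{AH}. The algebraic input that we use is due to Erman, Sam and Snowden \cite{ESS}. The closest probabilistic precursor is Kane's diffuse decomposition \cite{Kane}, which he applied to the invariance principle; see also \cite{DS}. Those decompositions are approximate, depend on a prescribed accuracy, and are uniform in the polynomial. Ours is exact and works at all scales at once, which is what an optimal rate requires, but it is not uniform. For chaoses that are close to normal, negative moments of the Malliavin matrix were obtained in \cite{HMP}.
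\end{rem}

The law of a non-constant Gaussian polynomial is known to have a density of fractional smoothness \cite{BKZ}. Theorem \ref{thm_structure} shows that there are only finitely many singular points.

\begin{cor}\label{cor_density}
Let $Z$ be a centered Gaussian vector in $\HH$ and $Q\in\PP$. Then $Q(Z)$ is either almost surely constant, or it has a density that is infinitely differentiable outside a finite set.
\end{cor}

\section{Main results: Bernoulli-shift processes}\label{sec_main}

Let $\{\epsilon_k\}_{k\in\Z}$ be IID with values in a measurable space, and let
\[
X_k=g\bigl(\{\epsilon_{k+j}\}_{j\in\Z}\bigr),\qquad k\in\Z,
\]
for a measurable map $g$ with values in $\HH$. Let $X_k'$ be obtained from $X_k$ by replacing $\epsilon_0$ with an independent copy. Following Wu \cite{Wu}, put $\theta_p(k)=\|X_k-X_k'\|_p$. The long-run covariance is $\bL=\sum_{k\in\Z}\E[\langle X_k,\cdot\rangle X_0]$. Under (i) and (ii) below, this series converges in trace norm.

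\begin{ass}\label{ass_main}
For some $2<p\le3$:
\begin{description}
\item[(i)] $\E[X_0]=0$ and $\|X_0\|_p<\infty$,
\item[(ii)] $\theta_p(k)=O(|k|^{-a})$ as $|k|\to\infty$, for every $a>0$,
\item[(iii)] $\bL h=0$ implies $\langle X_0,h\rangle=0$ almost surely.
\end{description}
\end{ass}

Condition (iii) holds for all uncorrelated sequences, in particular in the IID case, and whenever $\bL$ is injective. It does not ask for any number of positive eigenvalues.

For $D\in\N$, let $\SA_D$ be the class of subsets of a given Euclidean space that are Boolean combinations of at most $D$ sets $\{f\le0\}$, where each $f$ is a polynomial of degree at most $D$. The coefficients of $f$ are arbitrary. Our main result is the following.

\begin{thm}\label{thm_main}
Suppose that Assumption \ref{ass_main} holds. For every polynomial map $Q$ on $\HH$ and every $D\in\N$,
\[
\sup_{B\in\SA_D}\bigl|P\bigl(Q(n^{-1/2}S_n)\in B\bigr)-P\bigl(Q(Z_{\bL})\in B\bigr)\bigr|\lesssim n^{1-p/2}.
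\]
In particular, $\Delta_n(Q)\lesssim n^{1-p/2}$ for every $Q\in\PP$. The constant depends on $Q$, $D$ and the process.
\end{thm}

The same bound holds in the functional central limit theorem. Let $\mathcal W$ be an $\HH$-valued Brownian motion such that $\mathcal W(1)$ has covariance $\bL$, and let $\mathcal W_n(t)=n^{-1/2}S_{\lfloor nt\rfloor}$.

\begin{thm}\label{thm_path}
Suppose that Assumption \ref{ass_main} holds. For every polynomial map $Q$ on $L^2([0,1],\HH)\oplus\HH$ and every $D\in\N$,
\[
\sup_{B\in\SA_D}\bigl|P\bigl(Q(\mathcal W_n,\mathcal W_n(1))\in B\bigr)-P\bigl(Q(\mathcal W,\mathcal W(1))\in B\bigr)\bigr|\lesssim n^{1-p/2}.
\]
\end{thm}

The exponent $1-p/2$ cannot be improved even for IID real summands and $Q(x)=x$; see \cite{Pe}. By \cite{RT}, polynomials cannot be replaced by smooth functions. Two further features of the statement are unavoidable.

\begin{thm}\label{thm_sharp}
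\begin{description}
\item[(i)] If (i) and (ii) of Assumption \ref{ass_main} hold but (iii) fails, then $\Delta_n(Q)\not\to0$ for some linear $Q$.
\item[(ii)] If $\dim\HH=\infty$, there is a bounded IID sequence with $\sup_{\|h\|=1}\Delta_n(\langle\cdot,h\rangle)\ge1/2$ for all $n$. Hence the constant must depend on $Q$.
\end{description}
\end{thm}

\begin{rem}
The constants in Theorems \ref{thm_main} and \ref{thm_path} are not explicit. We have also not optimized the dependence condition: the proof uses Assumption \ref{ass_main} (ii) only for one large value of $a$. For special polynomials, such as centered balls, more moments can give a faster rate \cite{BG}. We do not pursue this here.
\end{rem}

Let $h_1,\dots,h_j$ span a subspace $E\subset\HH$. Applying Theorem \ref{thm_main} to $Q(x)=(\|x\|^2,\langle x,h_1\rangle,\dots,\langle x,h_j\rangle)$ and to half-spaces $B$ gives the following.

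\begin{cor}\label{cor_balls}
Under Assumption \ref{ass_main}, $\sup_{\mu\in E}\Delta_n(\|\cdot+\mu\|^2)\lesssim n^{1-p/2}$ for every finite dimensional subspace $E$.
\end{cor}

For processes satisfying (iii), this removes the logarithm and the eigenvalue condition from the bound of \cite{J18} under geometric dependence, and three moments suffice. The following examples go beyond balls.

\begin{ex}[von Mises statistics]
Let $\{U_k\}$ be IID in $[0,1]^\nu$ with law $\mu$ and empirical measure $\mu_n$. Take $X_k=\delta_{U_k}-\mu$ in the dual of the Sobolev space $H^s$, $s>\nu/2+1$. A smooth kernel $h$ in $j$ variables defines a bounded $j$-linear form on this space. Hence $n^{j/2}\int h\,d(\mu_n-\mu)^{\otimes j}$ converges at order $n^{-1/2}$, whatever the order and the rank of $h$. The same is true for Bernoulli shifts $\{U_k\}$ for which $\{X_k\}$ satisfies Assumption \ref{ass_main}. The diagonal terms matter here: degenerate U-statistics of low rank can converge more slowly \cite{Liu}.
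\end{ex}

\begin{ex}[Covariance operators]
Let $\{U_k\}$ be Hilbert space valued, and suppose that $X_k=U_k\otimes U_k-\E[U_0\otimes U_0]$ satisfies Assumption \ref{ass_main} in the space of Hilbert--Schmidt operators. For IID data, six moments suffice when $p=3$. The maps $x\mapsto\operatorname{tr}(x^j)$, $j\ge2$, are polynomials. So Theorem \ref{thm_main} covers, jointly, any finite number of even Schatten norms of the normalized estimation error.
\end{ex}

\begin{ex}[Self-normalization]
The set $\{u\le xv\}$ is a half-plane for each $x$. Hence Theorem \ref{thm_path} covers ratios of polynomials, such as $\|\mathcal W_n(1)\|^2/\int_0^1\|\mathcal W_n(t)-t\mathcal W_n(1)\|^2dt$.
\end{ex}

\section{Proofs}\label{sec_proofs}

We begin with the results that we take from the literature. Let $\bR$ be the graded real algebra whose elements of degree $j$ are arbitrary, possibly infinite, linear combinations of the monomials of degree $j$ in $x_1,x_2,\dots$. Every element of $\bR$ has bounded degree. Let $\bR_+$ be the ideal of elements without constant term. The first lemma follows from Theorems 1.1 and 2.2 in \cite{ESS}. For finitely many variables it is trivial.

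\begin{lem}\label{lem_ESS}
Let $\mathcal E$ be a set of homogeneous elements whose classes form a basis of $\bR_+/\bR_+^2$. Then $\mathcal E$ is algebraically independent and generates $\bR$.
\end{lem}

The next lemma is the integration by parts formula of Malliavin calculus \cite[Proposition 2.1.4]{Nu}, applied to $y\mapsto e^{\ic\langle\tau,y\rangle}$. Note that the Hilbert--Schmidt norm of the $l$-th Malliavin derivative of $g(Z)$ is at most $(\operatorname{tr}\bS)^{l/2}\|\nabla^lg(Z)\|$.

\begin{lem}\label{lem_Malliavin}
Let $Z$ be centered Gaussian with covariance $\bS$, and let $f:\HH\to\R^r$ be a polynomial map. Put $\mathbf M=\nabla f(Z)\bS\nabla f(Z)^*$ and assume that $1/\det\mathbf M$ has all moments. For each $b\in\N$ there are $C$ and $q$, depending only on $b$, $r$ and $\bS$, such that
\[
\bigl|\E\bigl[g(Z)e^{\ic\langle\tau,f(Z)\rangle}\bigr]\bigr|\le \frac{C}{(1+|\tau|)^{b}}\Bigl(1+\bigl\|1/\det\mathbf M\bigr\|_q+\max_{1\le l\le b+1}\|\nabla^lf(Z)\|_q\Bigr)^q\max_{0\le l\le b}\|\nabla^lg(Z)\|_4
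\]
for all $\tau\in\R^r$ and all smooth $g$ whose derivatives grow at most polynomially.
\end{lem}

Part (a) below is the Remez inequality of \cite{BrG}. Part (b) follows from Wongkew's bound on tubes around algebraic sets \cite{Wo}, because $\partial B$ lies in the zero set of a nonzero polynomial of degree at most $D^2$.

\begin{lem}\label{lem_volume}
\begin{description}
\item[(a)] If $f\neq0$ is a polynomial of degree at most $d$ and $I\subset\R^\nu$ is a unit cube, then $\operatorname{vol}\{u\in I:|f(u)|\le t\}\le4\nu\,(t/\sup_I|f|)^{1/d}$.
\item[(b)] If $B\subset\R^r$ is in $\SA_D$, then $\operatorname{vol}\{|y|\le\rho:\dist(y,\partial B)\le s\}\le C_{r,D}\,s\rho^{r-1}$ for all $s,\rho>0$.
\end{description}
\end{lem}

Finally, we use Rosenthal's inequality \cite{Pi}: for independent centered Hilbert space valued $\xi_i$ and $q\ge2$, we have $\|\sum\xi_i\|_q\le C_q\bigl((\sum\E\|\xi_i\|^2)^{1/2}+(\sum\E\|\xi_i\|^q)^{1/q}\bigr)$.

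\subsection{Proofs of Section \ref{sec_gauss}}

For each $j\ge1$ let $\YY_j$ be an algebraic basis of a complement of $\DD_j$ in $\PP_j$. Put $\YY=\bigcup_j\YY_j$ and $\YY_{<j}=\bigcup_{i<j}\YY_i$. By induction on the degree, every polynomial of degree less than $j$ is a polynomial in finitely many members of $\YY_{<j}$. This proves Theorem \ref{thm_structure} (i). Finite subsets of $\YY$ are regular, and any given regular family can be included in $\YY$.

Fix an orthonormal basis $\{e_l\}$. For a finite set $\FF\subset\YY$, let $(\FF)$ be the ideal of $\PP$ that it generates.

\begin{lem}\label{lem_algebra}
\begin{description}
\item[(a)] The set $\YY$ is algebraically independent. Hence $\PP$ is the polynomial ring $\R[\YY]$.
\item[(b)] If $f\in\PP_j$, $j\ge1$, and $\partial_lf\in(\FF)$ for all $l$, then $f\in\DD_j$.
\end{description}
\end{lem}

\begin{proof}
Restriction to the dense span of $\{e_l\}$ embeds $\PP$ in $\bR$, and $\partial_l$ becomes $\partial/\partial x_l$. If $g_1,g_2,\dots\in\bR$ are homogeneous of the same degree, then $\sum_lx_lg_l$ is a well defined element of $\bR$, since each monomial receives finitely many contributions. Euler's identity $jf=\sum_lx_l\partial_lf$ holds for $f\in\bR$ homogeneous of degree $j$. We claim that
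\begin{equation}\label{eq_claim}
\PP_j\cap\bR_+^2=\DD_j,\qquad j\ge1.
\end{equation}
This is clear for $j=1$. Assume it for all degrees below $j$. Then $\YY_{<j}$ is linearly independent modulo $\bR_+^2$, so it extends to a set $\mathcal E$ as in Lemma \ref{lem_ESS}. Let $f\in\PP_j\cap\bR_+^2$. It is a polynomial in members of $\mathcal E$ of degree less than $j$.

Suppose that some of these members lie outside $\YY_{<j}$, and let $z$ be such a member of maximal degree. Let $\partial_z$ be the derivation $\partial/\partial z$ of $\bR=\R[\mathcal E]$. For each $w\in\mathcal E$ occurring in $f$, the element $\partial_lw$ does not involve $z$. Indeed, if $w\in\YY_{<j}$ then $\partial_lw\in\R[\YY_{<j}]$, and otherwise $\deg\partial_lw<\deg z$. Also $\partial_zw$ is constant. So the derivation $\partial_l\partial_z-\partial_z\partial_l$ vanishes on every such $w$, and hence on $f$. Since $\partial_lf\in\PP_{j-1}\subset\R[\YY_{<j}]$, we get
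\[
\partial_l\partial_zf=\partial_z\partial_lf=0\qquad\text{for all }l.
\]
As $\partial_zf$ is homogeneous of positive degree, Euler's identity gives $\partial_zf=0$. This contradicts the choice of $z$. Thus $f\in\R[\YY_{<j}]$, so $f\in\DD_j$, and \eqref{eq_claim} follows.

By \eqref{eq_claim}, the whole of $\YY$ extends to a set $\mathcal E$ as in Lemma \ref{lem_ESS}, which proves (a). For (b), write $\partial_lf=\sum_{y\in\FF}y\,g_{y,l}$ with $g_{y,l}$ homogeneous of degree $j-1-\deg y$, or zero. Then
\[
jf=\sum_{y\in\FF}y\sum_lx_lg_{y,l}\in\bR_+^2,
\]
and \eqref{eq_claim} gives $f\in\DD_j$.
\end{proof}

\begin{lem}\label{lem_minor}
Let $y_1,\dots,y_r\in\YY$ be distinct and let $\FF\subset\YY$ be finite. Then some $r\times r$ minor of the matrix $(\partial_ly_i)_{l,i}$ does not belong to $(\FF)$.
\end{lem}

\begin{proof}
Suppose not. Set the variables in $\FF$ equal to zero. The resulting matrix has entries in the integral domain $\R[\YY\setminus\FF]$ and has rank less than $r$. So there are $c_1,\dots,c_r\in\R[\YY\setminus\FF]$, not all zero, with
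\begin{equation}\label{eq_relation}
\sum_ic_i\,\partial_ly_i\big|_{\FF=0}=0\qquad\text{for all }l.
\end{equation}
Let $\FF'$ be the finite set of variables that occur in the $c_i$. Substitute real numbers for these variables, in such a way that the $c_i$ take values $\tau_i$ that are not all zero. Let $j$ be the largest degree of a $y_i$ with $\tau_i\ne0$, and put $f=\sum_{\deg y_i=j}\tau_iy_i$.

After the substitution, \eqref{eq_relation} is an identity in the remaining variables, which we weight by their degrees. Its component of degree $j-1$ is obtained from $\partial_lf$ by setting the variables in $\FF\cup\FF'$ equal to zero. Hence $\partial_lf\in(\FF\cup\FF')$ for all $l$. Lemma \ref{lem_algebra} (b) gives $f\in\DD_j$, contrary to the choice of $\YY_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_structure} (ii) and (iii)]
We may assume $Y\subset\YY$, and we use induction on the largest degree $d$ in $Y$. If $d=1$, then $J_N$ is a positive constant for large $N$, and (ii) is trivial.

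Let $d\ge2$, and assume (iii) for regular families of smaller degree. Every $r\times r$ minor is a polynomial in $\YY_{<d}$, homogeneous of the weighted degree $d'=\sum_i(\deg y_i-1)\ge1$. Fix $L\in\N$. By Lemma \ref{lem_minor} we can choose minors $f_1,\dots,f_L$ successively so that
\[
f_a\notin(\FF_{a-1}),
\]
where $\FF_a\subset\YY_{<d}$ is the set of variables occurring in $f_1,\dots,f_a$, and $\FF_0=\emptyset$. Let $u_a\in\R^{\nu_a}$ collect the variables in $\FF_a\setminus\FF_{a-1}$. Then $f_a=f_a(u_1,\dots,u_a)$ contains a monomial in $u_a$ alone. Regard $f_a$ as a polynomial in $u_a$. By homogeneity, the coefficient of this monomial is a nonzero constant, independent of $u_1,\dots,u_{a-1}$.

The coefficients of a polynomial of degree at most $d'$ are bounded by $C(1+|v|)^{d'}$ times its supremum over the cube $v+[0,1]^{\nu_a}$. So the supremum of $|f_a|$ over this cube is at least $c(1+|v|)^{-d'}$. Applying Lemma \ref{lem_volume} (a) on each lattice cube, we obtain
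\begin{equation}\label{eq_slice}
\int\ind\{|f_a(u_1,\dots,u_a)|\le t\}\,(1+|u_a|)^{-\nu_a-2}\,du_a\le Ct^{1/d'},
\end{equation}
uniformly in $u_1,\dots,u_{a-1}$. By the induction hypothesis, the members of $\FF_L$, evaluated at $Z+x$, have a joint density bounded by $C(1+\|x\|)^C\prod_a(1+|u_a|)^{-\nu_a-2}$. Integrate out $u_L,\dots,u_1$ in this order, using \eqref{eq_slice}. This gives
\[
P\Bigl(\max_{a\le L}|f_a(Z+x)|\le t\Bigr)\le C(1+\|x\|)^C\,t^{L/d'}.
\]
By the Cauchy--Binet formula, $J_N\ge\max_af_a^2$ for large $N$. Since $L$ is arbitrary, (ii) follows.

It remains to deduce (iii) from (ii) in the same degree. Apply (ii) to an eigenbasis of the covariance $\bS$ of $Z$. For each $N$ we have $\det(\nabla Y\bS\nabla Y^*)\ge c_NJ_N$ with $c_N>0$. So all negative moments of this determinant at $Z+x$ are finite and grow at most polynomially in $\|x\|$. Lemma \ref{lem_Malliavin} gives, for every $b\in\N$,
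\begin{equation}\label{eq_decay}
\bigl|\E\bigl[g(Z+x)e^{\ic\langle\tau,Y(Z+x)\rangle}\bigr]\bigr|\le C_b\frac{(1+\|x\|)^{C_b}}{(1+|\tau|)^b}\max_{0\le l\le b}\|\nabla^lg(Z+x)\|_4.
\end{equation}
Taking for $g$ the monomials in $Y$, we see that the characteristic function of $Y(Z+x)$ is a Schwartz function, with seminorms of polynomial growth in $\|x\|$. Fourier inversion yields (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_density}]
After restriction to the support of $Z$, the covariance is injective. If $Q$ is not constant, write $Q=\Phi\circ Y$, and let $\pi$ be the Schwartz density of $Y(Z)$. Since $\Phi$ is not constant, $Q(Z)$ has a density. The polynomial $\Phi$ has finitely many critical values. If a compact interval $I$ contains none of them, then $1/|\nabla\Phi|$ grows at most polynomially on the closed semialgebraic set $\Phi^{-1}(I)$; see \cite[Sections 2.6 and 9.6]{BCR} for both facts. Put $\mathcal Lf=-\operatorname{div}(f\nabla\Phi/|\nabla\Phi|^2)$. For smooth $\varphi$ supported in the interior of $I$ and every $l$,
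\[
\bigl|\E\bigl[\varphi^{(l)}(Q(Z))\bigr]\bigr|=\Bigl|\int\varphi(\Phi(y))\,\mathcal L^l\pi(y)\,dy\Bigr|\le C_l\sup|\varphi|.
\]
Hence the density is smooth in the interior of $I$.
\end{proof}

\subsection{Proofs of Section \ref{sec_main}}

Both Berry--Esseen bounds are special cases of one result for weighted sums. Let $\KK$ be a separable Hilbert space, and let $\bA(t):\HH\to\KK$, $t\in[0,1]$, be bounded operators with $\|\bA(s)-\bA(t)\|\le C|s-t|^{1/2}$. Put $\bA_k=\bA(k/n)$ and
\[
W_n=n^{-1/2}\sum_{k=1}^n\bA_kX_k,\qquad\bS=\int_0^1\bA(t)\bL\bA(t)^*dt.
\]
Let $Z$ be centered Gaussian with covariance $\bS$.

\begin{thm}\label{thm_weighted}
Under Assumption \ref{ass_main}, for every polynomial map $Q$ on $\KK$ and every $D\in\N$,
\[
\sup_{B\in\SA_D}\bigl|P(Q(W_n)\in B)-P(Q(Z)\in B)\bigr|\lesssim n^{1-p/2}.
\]
\end{thm}

Theorem \ref{thm_main} is the case $\bA(t)=\mathrm{Id}$, and Theorem \ref{thm_path} is the case $\bA(t)x=(\ind_{[t,1]}x,\,x)$.

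We start with two reductions. If $\bS h=0$, then $\bL\bA(t)^*h=0$ for all $t$, so $\langle\bA(t)X_k,h\rangle=0$ almost surely by Assumption \ref{ass_main} (iii). We may therefore replace $\KK$ by $(\ker\bS)^\perp$ and assume that $\bS$ is injective. Next, write $Q=\Phi\circ Y$ as in Theorem \ref{thm_structure}. Preimages under $\Phi$ of sets in $\SA_D$ lie in some $\SA_{D'}$. So we may assume that $Q=Y=(y_1,\dots,y_r)$ is regular, with largest degree $d$.

Throughout, $n$ is large, and
\[
\varrho_n=n^{1-p/2},\qquad\kappa=\frac{p-2}{4},\qquad\gamma=\frac{\kappa}{2r+16},\qquad m=\lceil n^\delta\rceil.
\]
Here $\delta\in(0,\gamma)$ is a small constant that depends only on $r$, $d$ and $p$. The letter $c_0$ denotes exponents that depend only on $r$ and $d$ and may change from line to line. Note that $\varrho_n=n^{-2\kappa}\ge n^{-1/2}$.

We first replace $W_n$ by a one-dependent sum $W$. We then compare the characteristic functions of $Y(W)$ and $Y(Z)$, after localization, separately for $|\tau|\le n^\gamma$ and for $|\tau|>n^\gamma$.

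\subsubsection*{Approximation by a one-dependent sum}

Let $X_k^{(j)}=\E[X_k\mid\epsilon_i,\ |i-k|<j]$, so that $X_k^{(0)}=0$, and put $V_{k,j}=X_k^{(j)}-X_k^{(j-1)}$. Then $X_k=\sum_{j\ge1}V_{k,j}$ and
\[
\|V_{k,j}\|_p\le t_j:=\theta_p(j-1)+\theta_p(1-j).
\]
The sequence $t_j$ decays faster than any power of $j$. Let $\bar V_{k,j}$ be $V_{k,j}\ind\{\|V_{k,j}\|\le\sqrt n\}$ minus its mean, and define
\[
\bar X_k=\sum_{j\le m}\bar V_{k,j},\qquad W=n^{-1/2}\sum_{k=1}^n\bA_k\bar X_k=\sum_s\xi_s.
\]
Here $\xi_s$ collects the terms with $2m(s-1)<k\le2ms$. The $\xi_s$ are centered and one-dependent, and there are at most $n/m$ of them.

\begin{lem}\label{lem_approx}
\begin{description}
\item[(a)] For some $C$, we have $P(\|W_n-W\|>C\varrho_n)\lesssim\varrho_n$. Moreover, $\E\|X_0-\bar X_0\|\lesssim n^{-1/2}$.
\item[(b)] For all bilinear forms $T_2$ and trilinear forms $T_3$ of norm at most one,
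\[
\bigl|\E T_2[W,W]-\E T_2[Z,Z]\bigr|+\bigl|\E T_3[W,W,W]\bigr|\lesssim\varrho_n.
\]
\item[(c)] $\E\|\xi_s\|^2\lesssim m/n$, and $\E\|\xi_s\|^q\le C_q\,\varrho_nm/n$ for every $q\ge4$.
\end{description}
\end{lem}

\begin{proof}
For $q\ge p$, Markov's inequality gives
\begin{equation}\label{eq_trunc}
\begin{gathered}
\E\bigl[\|V_{k,j}\|\ind\{\|V_{k,j}\|>\sqrt n\}\bigr]\le t_j^p\,n^{(1-p)/2},\qquad\|V_{k,j}-\bar V_{k,j}\|_{p/(p-1)}\le2t_j^{p-1}\varrho_n,\\
\|\bar V_{k,j}\|_q\le2t_j^{p/q}\,n^{1/2-p/(2q)}.
\end{gathered}
\end{equation}

(a) The probability that $\|V_{k,j}\|>\sqrt n$ for some $k\le n$ and some $j$ is at most $\varrho_n\sum_jt_j^p$. The subtracted means contribute $O(\varrho_n)$ to $W$, by \eqref{eq_trunc}. The terms with $j>m$ contribute $O(1/n)$ to $W_n$ in $L^1$, and so exceed $\varrho_n$ with probability $O(\varrho_n)$. The second claim follows from \eqref{eq_trunc}.

(b) The expectation $\E T_3[\bA_{k_1}\bar V_{k_1,j_1},\bA_{k_2}\bar V_{k_2,j_2},\bA_{k_3}\bar V_{k_3,j_3}]$ vanishes unless the $k_i$ are within $2(j_1+j_2+j_3)$ of each other. By \eqref{eq_trunc} with $q=3$,
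\[
|\E T_3[W,W,W]|\lesssim n^{-1/2}\,n^{(3-p)/2}\sum_{j_1,j_2,j_3}(j_1+j_2+j_3)^2(t_{j_1}t_{j_2}t_{j_3})^{p/3}\lesssim\varrho_n.
\]
Similarly, $\E T_2[W,W]$ is $1/n$ times the sum of $\E T_2[\bA_k\bar V_{k,j},\bA_{k'}\bar V_{k',j'}]$ over $1\le k,k'\le n$ and $j,j'\le m$ with $|k-k'|<j+j'$. Replacing $\bar V$ by $V$ costs $O(\varrho_n)$, by \eqref{eq_trunc} and H\"older's inequality. Replacing $\bA_{k'}$ by $\bA_k$ costs $O(n^{-1/2})$. Extending the sum to all $k'\in\Z$ and all $j,j'$ costs $O(1/n)$. The result is $n^{-1}\sum_k\E T_2[\bA_kZ_{\bL},\bA_kZ_{\bL}]$. This is a Riemann sum for $\E T_2[Z,Z]$, with error $O(n^{-1/2})$.

(c) For fixed $j$, split the indices $k$ into residue classes modulo $2j$. Within each class the $\bar V_{k,j}$ are independent. This gives the bound for the second moment. For $q\ge4$, Rosenthal's inequality and \eqref{eq_trunc} give
\[
\|\xi_s\|_q\lesssim\sum_jj\Bigl(t_j\sqrt{m/n}+t_j^{p/q}\bigl(mn^{-p/2}\bigr)^{1/q}\Bigr).
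\]
Since $m\le\sqrt n$, we have $(m/n)^{q/2}\le mn^{-p/2}=\varrho_nm/n$, and (c) follows.
\end{proof}

\subsubsection*{Smooth test functions}

For a smooth function $\phi:\KK\to\mathbb C$ and $a\ge0$, put
\[
|\phi|_l=\max_{0\le i\le l}\sup_x\|\nabla^i\phi(x)\|,\qquad\NN_a(\phi)=\max_{0\le l\le4}\sup_x\,(1+\|x\|)^{-a}\bigl\|\E\nabla^l\phi(Z+x)\bigr\|.
\]
The following lemma uses a local cumulant expansion in the style of \cite{Ba,RR}. Its leading term involves the derivatives of $\phi$ only through Gaussian averages. For oscillating $\phi$, these are small by \eqref{eq_decay}.

\begin{lem}\label{lem_compare}
For each $a\ge0$ and all $\phi$ with $|\phi|_8<\infty$,
\[
|\E\phi(W)-\E\phi(Z)|\le C_a\,\varrho_n\bigl(\NN_a(\phi)+n^{-\kappa}|\phi|_8\bigr).
\]
\end{lem}

\begin{proof}
Let $|f|_4<\infty$ and $T_l=\E\nabla^lf(W)$. Fix $s$ and put $\Xi_i=\sum_{|s'-s|\le i}\xi_{s'}$. Let $\{\tilde\xi_{s'}\}$ be an independent copy of $\{\xi_{s'}\}$. Call a vector \emph{local} if it is a linear combination of the $\xi_{s'}$ and $\tilde\xi_{s'}$, $|s'-s|\le3$, with coefficients bounded by an absolute constant. We write $\approx$ for equality up to an integral of terms
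\[
\E\nabla^4f(W+x)[v_1,v_2,v_3,v_4],\qquad x,v_1,\dots,v_4\ \text{local},
\]
with respect to a signed measure of bounded total variation.

Since $\xi_s$ is centered and independent of $W-\Xi_1$, Taylor's formula, applied twice, gives
\begin{align*}
\E\nabla f(W)[\xi_s]&\approx\E\nabla^2f(W-\Xi_1)[\xi_s,\Xi_1]+\tfrac12\E\nabla^3f(W-\Xi_1)[\xi_s,\Xi_1,\Xi_1]\\
&\approx\E\nabla^2f(W-\Xi_2)[\xi_s,\Xi_1]+\E\nabla^3f(W-\Xi_2)[\xi_s,\Xi_1,\Xi_2-\Xi_1]\\
&\qquad+\tfrac12\E\nabla^3f(W-\Xi_1)[\xi_s,\Xi_1,\Xi_1].
\end{align*}
In the two third order terms, move the base point to $W-\Xi_3$, which is independent of the arguments. Then replace the arguments by their independent copies and move the base point to $W$. This replaces $\nabla^3f$ by $T_3$. In the second order term, $(\xi_s,\Xi_1)$ is independent of $W-\Xi_2$ and may be replaced by its copy $(\tilde\xi_s,\tilde\Xi_1)$. Moreover,
\[
\E\nabla^2f(W-\Xi_2)[\tilde\xi_s,\tilde\Xi_1]\approx\E T_2[\tilde\xi_s,\tilde\Xi_1]-\E\nabla^3f(W-\Xi_3)[\tilde\xi_s,\tilde\Xi_1,\Xi_2].
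\]
The last term is zero, because $\Xi_2$ is centered and independent of the other variables in it. By one-dependence, we arrive at
\begin{equation}\label{eq_cumulant}
\E\nabla f(W)[\xi_s]\approx\E T_2[\xi_s,W]+\tfrac12\E T_3[\xi_s,W,W].
\end{equation}

Take $Z$ independent of everything else, and let $U_t=\sqrt t\,W+\sqrt{1-t}\,Z$. For $f(y)=\E\phi(\sqrt t\,y+\sqrt{1-t}\,Z)$, Gaussian integration by parts gives
\[
\frac{d}{dt}\E\phi(U_t)=\frac1{2t}\bigl(\E\nabla f(W)[W]-\E T_2[Z,Z]\bigr).
\]
Sum \eqref{eq_cumulant} over $s$ and use Lemma \ref{lem_approx} (b). Since $\nabla^lf$ carries a factor $t^{l/2}$, we get
\begin{equation}\label{eq_derivative}
\Bigl|\frac{d}{dt}\E\phi(U_t)\Bigr|\lesssim\varrho_n\max_{l=2,3}\|\E\nabla^l\phi(U_t)\|+\sum_s\sup\bigl|\E\nabla^4\phi(U_t+x)[v_1,\dots,v_4]\bigr|.
\end{equation}
The supremum is over vectors $x,v_1,\dots,v_4$ that are local for $s$. Put $L_s=\sum_{|s'-s|\le4}(\|\xi_{s'}\|+\|\tilde\xi_{s'}\|)$. By Lemma \ref{lem_approx} (c),
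\begin{equation}\label{eq_Ls}
\sum_s\E\bigl[L_s^4(1+L_s)^a\bigr]\le C_a\varrho_n.
\end{equation}
A first consequence of \eqref{eq_derivative} is that $|\E\phi(U_t)-\E\phi(Z)|\lesssim\varrho_n|\phi|_4$ for all $t$. Applying this to directional derivatives of $\phi(\cdot+x)$, we obtain, for deterministic $x$ and $l\le4$,
\begin{equation}\label{eq_first}
\|\E\nabla^l\phi(U_t+x)\|\lesssim(1+\|x\|)^a\NN_a(\phi)+\varrho_n|\phi|_8.
\end{equation}
This bounds the first term in \eqref{eq_derivative}.

Now consider the $s$-th term of the sum. First delete $\xi_{s-5}$ and $\xi_{s+5}$ from $W$. They are independent of the local vectors, so this costs at most $C|\phi|_5\sqrt{m/n}\,\E[L_s^4]$. What remains of $W$ is $(W-\Xi_5)+\Xi_4$, and $W-\Xi_5$ is independent of $\Xi_4$ and of the local vectors jointly. We may therefore replace $W-\Xi_5$ by an independent copy of $W$, at a cost of the same order. Then \eqref{eq_first} applies conditionally, with the shift $x+\sqrt t\,\Xi_4$. Hence the $s$-th term is
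\[
\lesssim\E\bigl[L_s^4(1+L_s)^a\bigr]\Bigl(\NN_a(\phi)+\bigl(\varrho_n+\sqrt{m/n}\bigr)|\phi|_8\Bigr).
\]
Since $\varrho_n+\sqrt{m/n}\lesssim n^{-\kappa}$, the lemma follows from \eqref{eq_Ls} after integrating over $t$.
\end{proof}

\subsubsection*{Localization and high frequencies}

Fix a smooth nonincreasing function $\eta$ with $\eta=1$ on $(-\infty,1]$ and $\eta=0$ on $[2,\infty)$. Let $H=\frac12\sum_{k\in\Z}(X_k-X_k')$, and for $K\ge1$ put
\[
G_K(v)=\eta(\|v\|^2/K^2)\,v\otimes v,\qquad\bG_K=\int_0^1\E\,G_K(\bA(t)H)\,dt.
\]
The map $G_K$ is bounded and Lipschitz with values in the Hilbert--Schmidt operators, and $\bG_K$ increases with $K$.

We claim that $\bG_Kh=0$ for all $K$ only if $h=0$. Let $\mathcal G_i=\sigma(\epsilon_j:j\le i)$. Then
\[
\E[2H\mid\mathcal G_0]=\sum_{k\in\Z}\bigl(\E[X_k\mid\mathcal G_0]-\E[X_k\mid\mathcal G_{-1}]\bigr).
\]
Expanding the $X_k$ into martingale differences shows that this vector has covariance $\bL$. If $\bG_Kh=0$ for all $K$, then $\langle H,\bA(t)^*h\rangle=0$ almost surely for almost every $t$. So $\bL\bA(t)^*h=0$ for these $t$, which gives $\bS h=0$ and $h=0$.

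The vectors $h$ such that $\langle h,\cdot\rangle^2\le C\langle\bG_K\cdot,\cdot\rangle$ for some $C$ and $K$ form a linear space. It contains the range of every $\bG_K$, so it is dense by the claim. Choose an orthonormal basis $\{e_l\}$ of $\KK$ inside this space, and define $J_N$ by \eqref{eq_J} in this basis. By Theorem \ref{thm_structure} (ii) with $b=2/\delta$, we can fix $N$ such that
\begin{equation}\label{eq_small}
P\bigl(J_N(Z+x)\le2n^{-\delta}\bigr)\le C(1+\|x\|)^Cn^{-2}.
\end{equation}
Let $\Pi$ be the orthogonal projection onto the span of $e_1,\dots,e_N$. We can then fix $K$ and $c>0$ such that
\begin{equation}\label{eq_Gamma}
\langle\bG_K\zeta,\zeta\rangle\ge c\|\Pi\zeta\|^2\qquad\text{for all }\zeta\in\KK.
\end{equation}

Let $R$ run through the powers of two $1,2,4,\dots,R_n$, where $R_n\in(n^\delta/2,n^\delta]$. Put $\chi_1(x)=\eta(\|x\|^2)$, and $\chi_R(x)=\eta(\|x\|^2/R^2)-\eta(4\|x\|^2/R^2)$ for $R\ge2$. Further let
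\[
w_R(x)=\chi_R(x)\bigl(1-\eta(n^\delta J_N(x))\bigr),\qquad w=\sum_Rw_R.
\]
These functions take values in $[0,1]$, and $|w_R|_l+|w|_l\le C_ln^{c_0\delta l}$. On the support of $w_R$ we have $\|x\|\le2R$ and $J_N(x)\ge n^{-\delta}$. Define finite measures on $\R^r$ by
\[
\mu_R(B)=\E\bigl[w_R(W)\ind\{Y(W)\in B\}\bigr],\qquad\nu_R(B)=\E\bigl[\chi_R(Z)\ind\{Y(Z)\in B\}\bigr].
\]
Both are supported in a ball of radius $CR^d$. Finally, put $T_R=c_1\varrho_n^{-1}R^{-d}$, where $c_1\in(0,1]$ is a small constant. For small $\delta$ we have $n^\gamma\le T_R\le\sqrt n$.

The next proof linearizes the phase on a small part of the sample, in the spirit of \cite{G86}. It obtains independence by conditioning on most of the innovations, as in \cite{GH,J16}.

\begin{lem}\label{lem_high}
For every $b>0$, we have $|\hat\mu_R(\tau)|\le C_bn^{-b}$ for all $R$ and all $n^\gamma\le|\tau|\le T_R$.
\end{lem}

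\begin{proof}
Put $M=\lceil n^{1+\gamma/2}|\tau|^{-2}\rceil$. Then
\begin{equation}\label{eq_M}
n^{\gamma/2}\le M\le2n^{1-3\gamma/2},\qquad|\tau|M/n\le2n^{-\gamma/2}.
\end{equation}
Let $i_s=\lfloor(s-\frac12)n/M\rfloor$ for $1\le s\le M$. These indices are at distance more than $4m$ from each other and more than $m$ from $1$ and $n$. Represent $\epsilon_{i_s}$ as $\epsilon_s^{\sigma_s}$, where $\epsilon_s^+,\epsilon_s^-$ are independent copies of $\epsilon_0$ and the $\sigma_s$ are independent symmetric signs. The innovation $\epsilon_{i_s}$ enters only the $\bar X_k$ with $|k-i_s|<m$, and these depend only on innovations within distance $2m$ of $i_s$. Hence
\[
W=W^\circ+n^{-1/2}\sum_{s\le M}\sigma_sH_s,
\]
where $(W^\circ,H_1,\dots,H_M)$ is independent of the signs. The $H_s$ are independent, and $H_s$ has the law of $\frac12\sum_{|k|<m}\bA_{i_s+k}(\bar X_k-\bar X_k')$.

For $t\in[(s-1)/M,s/M]$, the last vector differs from $\bA(t)H$ in $L^1$ by $O(mn^{-1/2}+M^{-1/2})=O(n^{-\gamma/4})$. This follows from Lemma \ref{lem_approx} (a) and the H\"older continuity of $\bA$. So the mean of $M^{-1}\sum_sG_K(H_s)$ is within $O(n^{-\gamma/4})$ of $\bG_K$. By \eqref{eq_M} and Rosenthal's inequality with a large exponent, the event
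\[
\Omega_0=\Bigl\{\Bigl\|M^{-1}\sum_sG_K(H_s)-\bG_K\Bigr\|\le n^{-\gamma/8}\Bigr\}
\]
has probability $1-O(n^{-b})$.

Let $\mathcal I=\{s:\|H_s\|\le2K\}$. Condition on everything except the signs $\sigma_s$, $s\in\mathcal I$, and write $\E_\sigma$ for the conditional expectation. Then $W=x_0+u$, where $x_0$ is fixed and $u=n^{-1/2}\sum_{s\in\mathcal I}\sigma_sH_s$. With $\zeta=n^{-1/2}\nabla Y(x_0)^*\tau$, we have
\[
w_R(W)e^{\ic\langle\tau,Y(W)\rangle}=e^{\ic\langle\tau,Y(x_0)\rangle}F(u)\prod_{s\in\mathcal I}e^{\ic\sigma_s\langle\zeta,H_s\rangle},
\]
where
\[
F(u)=w_R(x_0+u)\,e^{\ic\Psi(u)},\qquad\Psi(u)=\bigl\langle\tau,\,Y(x_0+u)-Y(x_0)-\nabla Y(x_0)u\bigr\rangle.
\]

Consider the ball $\|u\|\le|\tau|^{-1/2}$. If $\|x_0\|>3n^\delta$, then $F$ vanishes on it. Otherwise, on this ball, $\|\nabla\Psi\|\lesssim n^{d\delta}|\tau|^{1/2}$ and $\|\nabla^l\Psi\|\lesssim n^{d\delta}|\tau|$ for $l\ge2$. In both cases $\|\nabla^lF\|\le C_l(n^{c_0\delta}|\tau|^{1/2})^l$ there. Let $F_L$ be the Taylor polynomial of $F$ at $0$ of degree $L-1$. Then
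\[
|F(u)-F_L(u)|\le C_L\bigl(n^{c_0\delta}|\tau|^{1/2}\|u\|\bigr)^L\qquad\text{for all }u.
\]
Inside the ball this is Taylor's formula. Outside it, $|F|$ and $|F_L|$ are separately bounded by the right hand side. Since $\E_\sigma\|u\|^L\le C_L(M/n)^{L/2}$, \eqref{eq_M} gives
\[
\E_\sigma|F(u)-F_L(u)|\le C_Ln^{(c_0\delta-\gamma/4)L}\le C_Ln^{-\gamma L/8}
\]
for small $\delta$. This is $O(n^{-b})$ for large $L$.

It remains to treat $F_L$ on $\Omega_0$. We may assume that $x_0$ lies in the support of $w_R$, since otherwise $F_L=0$. Then $\|\nabla Y(x_0)\|\lesssim R^d$. As $|\tau|\le T_R$ and $c_1$ is small, it follows that
\[
|\langle\zeta,H_s\rangle|\le1\qquad\text{for }s\in\mathcal I.
\]
The matrix $\nabla Y(x_0)\Pi\nabla Y(x_0)^*$ has determinant $J_N(x_0)\ge n^{-\delta}$ and norm $O(n^{c_0\delta})$. Hence
\[
\|\Pi\zeta\|^2\gtrsim n^{-c_0\delta}|\tau|^2/n,\qquad\|\zeta\|^2\lesssim n^{c_0\delta}|\tau|^2/n.
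\]
By \eqref{eq_Gamma} and $M|\tau|^2/n\ge n^{\gamma/2}$, on $\Omega_0$ and for small $\delta$,
\[
\sum_{s\in\mathcal I}\langle\zeta,H_s\rangle^2\ge M\bigl(c\|\Pi\zeta\|^2-n^{-\gamma/8}\|\zeta\|^2\bigr)\ge n^{\gamma/4}.
\]
Now $F_L(u)$ is a polynomial of degree less than $L$ in the signs, and the absolute values of its coefficients sum to at most $C_Ln^{2L}$. For each monomial, integrate out the signs that do not occur in it, and use $|\cos z|\le e^{-z^2/2}$ for $|z|\le1$. We obtain
\[
\Bigl|\E_\sigma\Bigl[F_L(u)\prod_{s\in\mathcal I}e^{\ic\sigma_s\langle\zeta,H_s\rangle}\Bigr]\Bigr|\le C_Ln^{2L}\exp\bigl(-(n^{\gamma/4}-L)/2\bigr),
\]
which completes the proof.
\end{proof}

\subsubsection*{Conclusion of the proofs}

We need a smoothing inequality for semialgebraic sets.

\begin{lem}\label{lem_smoothing}
Let $\mu$ and $\nu$ be finite measures on $\R^r$ supported in $\{|y|\le\rho\}$, and let $\rho,T\ge1$. For all $B\in\SA_D$,
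\[
|\mu(B)-\nu(B)|+\mu\bigl(\dist(\cdot,\partial B)\le1/T\bigr)\le C_{r,D}\,\rho^r\int_{|\tau|\le T}\Bigl(|\hat\mu-\hat\nu|+\frac{|\hat\nu|}{T}\Bigr)d\tau.
\]
\end{lem}

\begin{proof}
Let $\varphi$ be a Schwartz probability density that is positive on the closed unit ball and whose Fourier transform is supported in that ball. Put $\varphi_T(y)=T^r\varphi(Ty)$ and $I=\int_{|\tau|\le T}(|\hat\mu|+|\hat\nu|)\,d\tau$. The density of $\mu*\varphi_T$ is at most $I$. Also, $\mu(E)$ is at most a constant times the $\mu*\varphi_T$-measure of the $1/T$-neighborhood of $E$. By Lemma \ref{lem_volume} (b),
\begin{equation}\label{eq_tube}
\mu\bigl(\dist(\cdot,\partial B)\le s\bigr)\le CI\rho^{r-1}(s+1/T),\qquad s>0.
\end{equation}
The same holds for $\nu$, and with $B$ replaced by $B'=B\cap\{|y|\le\rho\}$. Therefore
\[
|\mu(B)-\mu*\varphi_T(B')|\le\int\mu\bigl(\dist(\cdot,\partial B')\le|z|/T\bigr)\varphi(z)\,dz\le CI\rho^{r-1}/T,
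\]
and likewise for $\nu$. By Fourier inversion, $|(\mu-\nu)*\varphi_T(B')|\le C\rho^r\int_{|\tau|\le T}|\hat\mu-\hat\nu|\,d\tau$. These bounds, together with \eqref{eq_tube} for $s=1/T$ and $|\hat\mu|\le|\hat\nu|+|\hat\mu-\hat\nu|$, prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_weighted}]
Put $\phi_{R,\tau}=\chi_Re^{\ic\langle\tau,Y\rangle}$. For $l\le4$ and unit vectors $v_i$, the function $\nabla^l\phi_{R,\tau}[v_1,\dots,v_l]$ is a sum of terms $\tau^\alpha g_\alpha e^{\ic\langle\tau,Y\rangle}$ with $|\alpha|\le4$. The derivatives of the $g_\alpha$ grow at most polynomially, uniformly in $R$ and in the $v_i$. For $R\ge2$, the $g_\alpha$ vanish on the ball of radius $R/2$. Hence \eqref{eq_decay} shows that for every $b$ there is an $a$ with
\begin{equation}\label{eq_gauss}
|\hat\nu_R(\tau)|\le\NN_a(\phi_{R,\tau})\le C_bR^{-b}(1+|\tau|)^{-b}.
\end{equation}
We take $b=dr+d+r+1$, and enlarge $a$ below when necessary.

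Let $|\tau|\le n^\gamma$ and $\phi=w_Re^{\ic\langle\tau,Y\rangle}$. Then $|\phi|_8+|\phi_{R,\tau}|_8\lesssim n^{8\gamma+c_0\delta}$. The difference $\phi-\phi_{R,\tau}$ is supported in $\{J_N\le2n^{-\delta}\}$. So \eqref{eq_small} gives $\NN_a(\phi-\phi_{R,\tau})\lesssim n^{8\gamma+c_0\delta-2}$. Lemma \ref{lem_compare} and \eqref{eq_gauss} now yield
\[
|\hat\mu_R(\tau)-\hat\nu_R(\tau)|\lesssim\varrho_nR^{-b}(1+|\tau|)^{-b}+\varrho_nn^{-\kappa+8\gamma+c_0\delta}.
\]
Since $(r+8)\gamma=\kappa/2$, the integral of this bound over $|\tau|\le n^\gamma$ is $O(\varrho_nR^{-b}+\varrho_nn^{-\kappa/2+c_0\delta})$. For $n^\gamma\le|\tau|\le T_R$, both $\hat\mu_R$ and $\hat\nu_R$ are smaller than any power of $1/n$, by Lemma \ref{lem_high} and by \eqref{eq_gauss} with a large exponent. Moreover, $T_R^{-1}\int|\hat\nu_R|\,d\tau\lesssim\varrho_nR^{d-b}$. Apply Lemma \ref{lem_smoothing} with $\rho=CR^d$ and $T=T_R$, and sum over $R$. For small $\delta$, uniformly in $B\in\SA_D$,
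\begin{equation}\label{eq_sum}
\sum_R\Bigl(|\mu_R(B)-\nu_R(B)|+\mu_R\bigl(\dist(\cdot,\partial B)\le1/T_R\bigr)\Bigr)\lesssim\varrho_n\sum_RR^{dr}\bigl(R^{d-b}+n^{-\kappa/2+c_0\delta}\bigr)\lesssim\varrho_n.
\end{equation}

Next we remove the localization. The function $1-w$ is supported in $\{\|y\|\ge R_n\}\cup\{J_N(y)\le2n^{-\delta}\}$. By \eqref{eq_small} and Markov's inequality, $Z+x$ lies in this set with probability at most $C(1+\|x\|)^an^{-2}$. Hence $\NN_a(1-w)\lesssim n^{c_0\delta-2}$. Since also $|1-w|_8\lesssim n^{c_0\delta}$, Lemma \ref{lem_compare} gives, for small $\delta$,
\begin{equation}\label{eq_cut}
\E[1-w(W)]\lesssim\varrho_n.
\end{equation}

Finally, suppose that $\|W_n-W\|\le C\varrho_n$ and $w_R(W)\ne0$. Then $|Y(W_n)-Y(W)|\le C'R^d\varrho_n\le1/T_R$, provided $c_1$ is small. So if exactly one of $Y(W_n)$ and $Y(W)$ lies in $B$, then $\dist(Y(W),\partial B)\le1/T_R$. By Lemma \ref{lem_approx} (a) and \eqref{eq_cut},
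\[
\Bigl|P(Y(W_n)\in B)-\sum_R\mu_R(B)\Bigr|\lesssim\varrho_n+\sum_R\mu_R\bigl(\dist(\cdot,\partial B)\le1/T_R\bigr).
\]
Also $|P(Y(Z)\in B)-\sum_R\nu_R(B)|\le P(\|Z\|\ge R_n)\lesssim\varrho_n$. The theorem now follows from \eqref{eq_sum}.

The parameters are chosen in the order $\delta$, $N$, $K$, $c_1$, $a$. There is no circularity, because the exponents $c_0$ do not depend on any of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sharp}]
(i) Let $\bL h=0$ and $P(\langle X_0,h\rangle\ne0)>0$, and put $Q=\langle\cdot,h\rangle$. Then $Q(Z_{\bL})=0$ almost surely, so $P(Q(S_n)\ne0)\le2\Delta_n(Q)$. Since $X_{n+1}=S_{n+1}-S_n$,
\[
0<P(Q(X_0)\ne0)\le2\Delta_n(Q)+2\Delta_{n+1}(Q)\qquad\text{for all }n.
\]
(ii) Let $\{e_j\}$ be orthonormal, and let $X_0$ take each of the values $e_j$ and $-e_j$ with probability $2^{-j-1}$, $j\ge1$. For fixed $n$, we have $P(\langle S_n,e_j\rangle=0)\ge(1-2^{-j})^n\to1$ as $j\to\infty$. On the other hand, $\langle Z_{\bL},e_j\rangle$ has a continuous symmetric law.
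\end{proof}

\end{document}
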